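\documentclass[10pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb}

\def\C{\mathbb{C}}
\def\H{\mathbb{H}}
\def\e{\varepsilon}
\def\fu{\mathfrak{u}}
\def\fm{\mathfrak{m}}
\def\cK{\mathcal{K}}
\def\cN{\mathcal{N}}
\def\la{\langle}
\def\ra{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Einstein manifolds with almost complex hyperbolic curvature are K\"{a}hler}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed Einstein manifold of real dimension $2n \geq 6$ whose curvature tensor is everywhere close to that of $\C\H^n$ is K\"{a}hler, after possibly passing to a double cover.
No almost complex structure is assumed, and the required closeness depends only on $n$.
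The same conclusion holds near an explicit open set of negatively curved K\"{a}hler--Einstein curvature tensors.
In the other direction, we construct metrics on covers of any compact ball quotient which have curvature arbitrarily close to that of $\C\H^n$ and arbitrarily short closed geodesics.
\end{abstract}

\maketitle

\section{Introduction}\label{section:intro}

Gromov \cite{Gromov} showed that a closed manifold of dimension at least four with sectional curvature close enough to $-1$ carries a hyperbolic metric, where ``close enough'' depends on the size of the manifold.
The branched covers of Gromov and Thurston \cite{GT} show that this dependence cannot be removed.
So a pinching condition in negative curvature which depends only on the dimension should not be expected to recover the model geometry.
One can still ask whether it recovers the holonomy of the model.
For complex hyperbolic space $\C\H^n$ this is the question of whether curvature alone can force a metric to be K\"{a}hler.

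The usual pinching results about $\C\H^n$ start from a K\"{a}hler manifold.
Hern\'{a}ndez \cite{Hernandez} and Yau and Zheng \cite{YZ} proved that a negatively $1/4$-pinched Riemannian metric on a compact K\"{a}hler manifold of complex dimension at least two is complex hyperbolic.
Deraux and Seshadri \cite{DS} estimated the Chern numbers of almost $1/4$-pinched K\"{a}hler metrics.
Minemyer \cite{Minemyer} showed that the first of these results is unstable, by putting almost $1/4$-pinched Riemannian metrics on the branched covers of ball quotients found by Stover and Toledo \cite{ST}.
Guenancia and Hamenst\"{a}dt \cite{GH} later proved that some of these covers have negatively curved K\"{a}hler--Einstein metrics.

In our main result the K\"{a}hler condition is the conclusion.
For an orthogonal complex structure $J$ on a Euclidean space of dimension $2n$, let $R_J$ be the curvature tensor with constant holomorphic sectional curvature $-4$.
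Call a Riemannian metric {\it $\e$-close to $\C\H^n$} if every tangent space has some $J$ for which $|R - R_J| < \e$.
These complex structures are not required to vary continuously.

\begin{theorem}\label{thm:main}
For every $n \geq 3$ there exists $\e(n) > 0$ with the following property.
Let $(M,g)$ be a closed Einstein manifold of dimension $2n$ which is $\e(n)$-close to $\C\H^n$.
Then $g$ is a K\"{a}hler metric, either on $M$ or on a double cover of $M$.
In particular, $M$ or this cover is a complex projective manifold with ample canonical bundle.
\end{theorem}

No bound on the volume, diameter, or injectivity radius is assumed.
The double cover accounts for antiholomorphic holonomy.
We in fact prove a more general statement, Theorem \ref{thm:general}.
There the Einstein condition is weakened to $\operatorname{div} R = 0$, and $R_J$ is replaced by any compact family of K\"{a}hler--Einstein curvature tensors satisfying two explicit inequalities.
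Such families need not be near a symmetric space (Remark \ref{rmk:GH}).

One consequence is a limit on how far the metrics of \cite{Minemyer} can be improved.

\begin{cor}\label{cor:ST}
For $n \geq 3$ the constant $\e(n)$ can be chosen so that the following holds.
If $X$ is a cyclic cover of degree $d \geq 2$ of a compact quotient of $\C\H^n$, totally branched along a nonempty smooth totally geodesic divisor, then no Einstein metric on $X$ is $\e(n)$-close to $\C\H^n$.
\end{cor}

Closeness of curvature tensors is much weaker than closeness of metrics.
Our second theorem makes this precise.

\begin{theorem}\label{thm:flexible}
Let $M$ be a compact complex hyperbolic manifold of complex dimension $n \geq 2$, and let $\e > 0$.
Then some finite cover of $M$ has a Riemannian metric which is $\e$-close to $\C\H^n$ and has a closed geodesic of length less than $\e$.
\end{theorem}

Passing to a cover does not decrease the systole.
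Hence, as $\e \to 0$, the bi-Lipschitz distance from these metrics to the locally symmetric ones tends to infinity.

The closest earlier results to Theorem \ref{thm:main} that we know of are of two kinds.
Koiso \cite{Koiso} proved, under a hypothesis on the deformations of the complex structure, that Einstein metrics near a given negative K\"{a}hler--Einstein metric are K\"{a}hler; see also \cite{DWW}.
There a K\"{a}hler metric is given in advance, and the size of the neighborhood depends on it.
In dimension four, Wu \cite{Wu} and LeBrun \cite{LeBrun} showed that the open condition $\det W^+ > 0$ makes a closed oriented Einstein manifold conformally K\"{a}hler up to a double cover; see also \cite{CD}.
That condition singles out positive scalar curvature.

Two questions are left open here.
Our method does not cover $n=2$, where the key estimate degenerates (Remark \ref{rmk:n=2}).
We also do not know whether a closed manifold which is $\e$-close to $\C\H^n$, but not Einstein, must have a finite cover diffeomorphic to a K\"{a}hler manifold.

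\subsection*{Outline of the proofs}
The curvature operator of $g$ has a distinguished simple eigenvalue, and its eigenline determines an almost complex structure $J$ up to sign.
Let $\xi$ be the torsion of $J$, so that $g$ is K\"{a}hler exactly when $\xi = 0$.
The Bianchi identities show that $\xi$ is uniformly small (Lemma \ref{lemma:J}).

To pass from small to zero we use that the Levi-Civita connection of an Einstein metric is a Yang--Mills connection.
The component of the Yang--Mills equation orthogonal to $\fu(n)$ can be read as a homogeneous linear equation for $\xi$.
We show that this equation is coercive modulo changes of $J$ when $n \geq 3$ (Lemma \ref{lemma:stability}).
The estimate combines the Weitzenb\"{o}ck formula of Bourguignon and Lawson \cite{BL} with an integration by parts in the style of Calabi and Vesentini \cite{CV}.
It uses no Sobolev inequality, which is why the constants are independent of $M$.
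Finally, the eigenvector equation that defined $J$ removes the freedom to change $J$.

For Theorem \ref{thm:flexible} we vary the metric slowly across a wide collar, an idea taken from \cite{GT}, \cite{FJ}, and \cite{Minemyer}.
In \cite{Minemyer} the horizontal distribution is made integrable, which changes the curvature tensor by a definite amount.
We instead keep the contact distribution fixed and vary only the CR structure.

\section{K\"{a}hler curvature tensors and almost Hermitian metrics}\label{section:formulas}

This section collects the curvature formulas that we need and then proves the main estimate, Lemma \ref{lemma:stability}.
Our convention is $R(X,Y) = [\nabla_X, \nabla_Y] - \nabla_{[X,Y]}$, and we regard $R$ as a $2$-form with values in the skew-symmetric endomorphisms.
These carry the invariant inner product $-\frac12 \operatorname{tr}(AB)$.
Throughout, $(e_j)$ is a real orthonormal basis and
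	\[ \rho = 2(n+1). \]
The curvature operator is the symmetric map $\widehat{R}(A) = \frac12 \sum_j R(e_j, Ae_j)$.

\subsection{Admissible curvature tensors}\label{subsection:admissible}
Let $J$ be an orthogonal complex structure on a $2n$-dimensional Euclidean space $T$.
Write $\mathfrak{so}(T) = \fu \oplus \fm$, where the elements of $\fu$ commute with $J$ and those of $\fm$ anticommute with $J$.
Then $[\fu,\fm] \subset \fm$ and $[\fm,\fm] \subset \fu$.
With the complex structure $A \mapsto JA$, the $\mathrm{U}(n)$-module $\fm$ is isomorphic to $\Lambda^2 T^{1,0}$.

Let $K$ be an algebraic curvature tensor which is K\"{a}hler for $J$, so that $K(JX,JY) = K(X,Y) \in \fu$.
Extend the inner product complex bilinearly, let $(Z_i)$ be a unitary basis of $T^{1,0}$, and put
	\[ K_{k \bar l i \bar j} = - \la K(Z_k, \bar Z_l) Z_i, \bar Z_j \ra . \]
These components are symmetric in $k,i$ and in $l,j$.
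We call $K$ {\it admissible} if its Ricci tensor is $-\rho$ times the metric and
	\begin{align}
	\sum K_{l \bar k i \bar j} \, x_k^i \, \overline{x_l^j} &> 0 && \text{for all complex matrices } x \neq 0, \label{eqn:A1} \\
	\sum K_{k \bar l i \bar j} \, y^{ki} \, \overline{y^{lj}} &< \frac{2\rho}{3} |y|^2 && \text{for all complex symmetric matrices } y \neq 0. \label{eqn:A2}
	\end{align}
Condition \eqref{eqn:A1} is the very strong negativity of Siu \cite{Siu}.
Taking $x$ of rank one shows that it implies negative bisectional curvature.
The form in \eqref{eqn:A2} is the one studied in \cite{CV}.
Admissibility is unchanged when $J$ is replaced by $-J$.

For $K = R_J$ we have $K_{k \bar l i \bar j} = 2(\delta_{kl}\delta_{ij} + \delta_{kj}\delta_{il})$.
The Ricci curvature is $-\rho$, and the left sides of \eqref{eqn:A1} and \eqref{eqn:A2} are $2|x|^2 + 2|\operatorname{tr} x|^2$ and $4|y|^2$.
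Therefore
	\begin{equation}\label{eqn:CH admissible}
	R_J \text{ is admissible if and only if } n \geq 3.
	\end{equation}

A real linear map $\eta : T \to \fm$ splits as $\eta = a + b$, where $a$ is complex linear and $b$ is complex antilinear.
Define
	\[ (\cN \eta)_X = \sum_j [K(e_j,X), \eta_{e_j}]. \]

\begin{lemma}\label{lemma:algebra}
Let $\cK$ be a compact set of admissible tensors.
There exists $c_0 > 0$ such that the following hold for all $K \in \cK$.
	\begin{enumerate}
	\item $\widehat{K}(J) = \rho J$, and $\rho$ is a simple eigenvalue of $\widehat{K}$.
	\item $\la \cN \eta, \eta \ra \geq c_0 |a|^2 + (c_0 - \rho) |b|^2$ for all $\eta = a+b$.
	\end{enumerate}
\end{lemma}

\begin{proof}
The equation $\widehat{K}(J) = \rho J$ is the Einstein condition, and $\widehat{K}$ vanishes on $\fm$.
Identify $\fu$ with the Hermitian matrices, so that $J$ becomes the identity.
Negative bisectional curvature says that $\widehat{K}$ sends every nonzero positive semidefinite matrix to a positive definite one.
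If the $\rho$-eigenspace contained a nonscalar matrix, then by adding a multiple of the identity we would find in it a nonzero singular positive semidefinite matrix.
This is impossible, which proves (1).

For (2), extend $\eta$ complex linearly and put $a_k = \eta(Z_k)$ and $b_k = \eta(\bar Z_k)$.
These are elements of $\Lambda^2 T^{1,0}$, with components $a_k^{im}$ and $b_k^{im}$ which are skew in $i,m$.
The norms of $a$ and $b$ are the norms of these arrays, up to a common factor that we ignore.
Since $K$ has type $(1,1)$,
	\[ (\cN\eta)(Z_l) = - \sum_k K(Z_l, \bar Z_k) \cdot a_k, \qquad (\cN\eta)(\bar Z_l) = \sum_k K(Z_k, \bar Z_l) \cdot b_k . \]
The curvature acts on both upper indices, and the two contributions to $\la \cN\eta, \eta \ra$ are equal.
Thus
	\begin{equation}\label{eqn:N}
	\la \cN \eta, \eta \ra = 2 \sum K_{l \bar k i \bar j} \, a_k^{im} \, \overline{a_l^{jm}} - 2 \sum K_{k \bar l i \bar j} \, b_k^{im} \, \overline{b_l^{jm}} .
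	\end{equation}
The first term is positive definite in $a$, by \eqref{eqn:A1} applied for each $m$.

In the second term we may replace $b$ by $y = \frac12(b + b')$, where $(b')_k^{im} = b_i^{km}$.
Skew symmetry gives $b_i^{mk} = -(b')_k^{im}$, and so
	\[ 0 \leq \sum \left| b_k^{im} + b_i^{mk} + b_m^{ki} \right|^2 = 3|b|^2 - 6 \la b', b \ra . \]
Hence $|y|^2 = \frac12 |b|^2 + \frac12 \la b', b \ra \leq \frac34 |b|^2$.
By compactness, the constant $2\rho/3$ in \eqref{eqn:A2} can be replaced on $\cK$ by some positive $\mu < 2\rho/3$.
The second term of \eqref{eqn:N} is then at least $-\frac32 \mu |b|^2$, and $\frac32 \mu < \rho$.
\end{proof}

\begin{remark}\label{rmk:GH}
Admissible tensors also arise away from $R_J$.
The metrics of \cite{GH} are modeled on a K\"{a}hler--Einstein metric on the $d$-fold cover of $\C\H^n$ branched along $\C\H^{n-1}$, which is described explicitly in \cite{LM}.
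Let $Z_n$ span the complex radial direction.
Up to symmetries, the nonzero components of the model curvature are
	\begin{gather*}
	K_{k \bar l i \bar j} = 2(1+A)(\delta_{kl}\delta_{ij} + \delta_{kj}\delta_{il}), \qquad K_{n \bar n i \bar j} = 2(1-nA)\delta_{ij}, \\
	K_{n \bar n n \bar n} = 4 + 2n(n-1)A,
	\end{gather*}
where $i,j,k,l < n$ and $0 \leq A \leq (d-1)/(nd+1)$.
These tensors satisfy \eqref{eqn:A1}, and for $n \geq 3$ the largest eigenvalue of the form in \eqref{eqn:A2} is $K_{n \bar n n \bar n}$.
For $d = 2$ they are therefore all admissible once $n \geq 5$.
This remark is not used below.
\end{remark}

\subsection{The torsion of an almost Hermitian metric}\label{subsection:torsion}
Let $(M,g,J)$ be a closed almost Hermitian manifold, so that $\fu$ and $\fm$ are now bundles.
Define
	\[ \xi_X = \tfrac12 J \nabla_X J, \qquad D = \nabla - \xi . \]
Then $\xi$ is an $\fm$-valued $1$-form, and $D$ is a metric connection with $DJ = 0$.
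Let $F$ be the curvature of $D$.
On forms with values in $\mathfrak{so}(TM)$, let $d_D$ be the exterior derivative defined by $D$ and let $d_D^*$ be its adjoint.
For $1$-forms we write $[\alpha \wedge \beta](X,Y) = [\alpha_X, \beta_Y] - [\alpha_Y, \beta_X]$, so that $d_\nabla \beta = d_D \beta + [\xi \wedge \beta]$.
The components of $R$ in $\fu$ and $\fm$ are
	\begin{equation}\label{eqn:components}
	R^\fu = F + \tfrac12 [\xi \wedge \xi], \qquad R^\fm = d_D \xi .
	\end{equation}

Now suppose that $\operatorname{div} R = 0$, that is, $\sum_j (\nabla_{e_j} R)(e_j, \cdot) = 0$.
Every Einstein metric has this property, by the second Bianchi identity.
It says that $R$ is $L^2$-orthogonal to $d_\nabla \beta$ for every $\beta$.
Taking $\beta$ with values in $\fm$, and then in $\fu$, gives
	\begin{align}
	Q(\xi, \eta) &= 0 && \text{for all } \eta \in \Omega^1(\fm), \label{eqn:YM m} \\
	\int_M \la R^\fu, d_D \zeta \ra &= - \int_M \la R^\fm, [\xi \wedge \zeta] \ra && \text{for all } \zeta \in \Omega^1(\fu), \label{eqn:YM u}
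	\end{align}
where $Q$ is the symmetric bilinear form on $\Omega^1(\fm)$ defined by
	\[ Q(\alpha,\beta) = \int_M \la d_D \alpha, d_D \beta \ra + \la R^\fu, [\alpha \wedge \beta] \ra . \]

\subsection{The Stability Lemma}
From now on $\cK$ is a compact $\mathrm{O}(2n)$-invariant set of admissible tensors.
Invariance lets us regard it as a set of tensors on any tangent space.
Until the end of Subsection \ref{subsection:vanishing}, all constants, including those implicit in $O(\cdot)$, depend only on $n$ and $\cK$.
We write $\| \cdot \|$ for the $L^2$-norm and put $\|s\|_1^2 = \|s\|^2 + \|Ds\|^2$, where $D$ acts on every index of $s$.

Say that $J$ is {\it $\delta$-adapted} if $|\xi| \leq \delta$ everywhere and if, at each point, $|R - K| \leq \delta$ for some $K \in \cK$ which is K\"{a}hler for $J$.

\begin{lemma}\label{lemma:stability}
There exist $\delta_0, c > 0$ such that, on every closed almost Hermitian manifold for which $J$ is $\delta_0$-adapted,
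	\[ Q(\eta,\eta) + \| d_D^* \eta \|^2 \geq c \, \| \eta \|_1^2 \qquad \text{for all } \eta \in \Omega^1(\fm). \]
\end{lemma}

\begin{proof}
Suppose that $J$ is $\delta$-adapted with $\delta \leq 1$.
By \eqref{eqn:components}, both $F$ and $R^\fu$ equal $K + O(\delta)$ at each point.
Define $\cN_F$ in the same way as $\cN$, with $F$ in place of $K$.
The Weitzenb\"{o}ck formula for bundle-valued $1$-forms \cite{BL} states that $d_D d_D^* + d_D^* d_D$ is the sum of the rough Laplacian, the Ricci endomorphism, and $\cN_F$.
This rough Laplacian uses $\nabla$ on the form index, and using $D$ there changes the derivative of $\eta$ by $O(\delta)|\eta|$.
Invariance of the inner product gives $\la F, [\eta \wedge \eta] \ra = \la \cN_F \eta, \eta \ra$.
Therefore
	\begin{equation}\label{eqn:Weitzenbock}
	Q(\eta,\eta) + \| d_D^* \eta \|^2 = \|D\eta\|^2 - \rho \|\eta\|^2 + 2 \int_M \la \cN_F \eta, \eta \ra + O(\delta) \|\eta\|_1^2 .
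	\end{equation}

We next bound $\|D\eta\|$ from below.
The splitting $\eta = a + b$ is orthogonal and $D$-parallel.
As an element of $\fu$, the endomorphism $J$ acts on $\fm$ by $2\sqrt{-1}$.
So it acts on $a$ by $\sqrt{-1}$ and on $b$ by $3\sqrt{-1}$.
Let $(s,m)$ be either $(a,1)$ or $(b,3)$, and use the Hermitian inner product.
The divergence of the $1$-form $X \mapsto \la D_{JX} s, s \ra$ is
	\[ \sum_j \la D^2_{e_j, Je_j} s, s \ra + \sum_j \la D_{Je_j} s, D_{e_j} s \ra + O(\delta) |s| |Ds| . \]
The second sum has absolute value at most $|Ds|^2$.
The tensor $\sum_j e_j \otimes Je_j$ is skew, so in the first sum
	\[ \sum_j D^2_{e_j, Je_j} s = \frac12 \sum_j F(e_j, Je_j) \cdot s = \sqrt{-1} \, m \rho \, s + O(\delta)|s| \]
by Lemma \ref{lemma:algebra}(1).
A divergence has integral zero, and hence $\|Ds\|^2 \geq m \rho \|s\|^2 - O(\delta)\|s\|_1^2$.
Adding the two cases gives
	\begin{equation}\label{eqn:gradient}
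	\|D\eta\|^2 \geq \rho \|a\|^2 + 3\rho \|b\|^2 - O(\delta) \|\eta\|_1^2 .
	\end{equation}

Insert \eqref{eqn:gradient} and Lemma \ref{lemma:algebra}(2) into \eqref{eqn:Weitzenbock}.
The terms containing $\rho$ cancel, leaving
	\[ Q(\eta,\eta) + \| d_D^* \eta \|^2 \geq 2c_0 \|\eta\|^2 - O(\delta) \|\eta\|_1^2 . \]
Equation \eqref{eqn:Weitzenbock} also shows that the left side is at least $\|D\eta\|^2 - C\|\eta\|^2 - O(\delta)\|\eta\|_1^2$ for a constant $C$.
Add a small multiple of this second bound to the first, and then take $\delta$ small.
\end{proof}

\begin{remark}\label{rmk:n=2}
For $K = R_J$ we have $\mu = 4$, and the coefficient of $\|b\|^2$ that this argument yields is $2\rho - 3\mu = 4(n-2)$.
This is the only source of the restriction $n \geq 3$ in Theorem \ref{thm:main}.
\end{remark}

\section{Rigidity with the Einstein condition and flexibility without it}\label{section:proofs}

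In this section we construct an adapted almost complex structure from the curvature and show that it is parallel.
We then build the metrics of Theorem \ref{thm:flexible}.
Say that a metric is {\it $\e$-close to $\cK$} if its curvature tensor is within $\e$ of $\cK$ at every point.

\subsection{The almost complex structure $J$}

\begin{lemma}\label{lemma:J}
Let $(M,g)$ be a closed manifold with $\operatorname{div} R = 0$ which is $\e$-close to $\cK$, where $\e$ is sufficiently small.
On a cover of $M$ of degree at most two there exist an orthogonal almost complex structure $J$ and a section $\varphi$ of $\fu$ such that
	\begin{enumerate}
	\item $\varphi = J + O(\e)$, and $\widehat{R}(\varphi)$ is a multiple of $\varphi$ at every point,
	\item $J$ is $O(\sqrt{\e})$-adapted.
	\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lemma:algebra}(1) and compactness, $\rho$ is uniformly separated from the other eigenvalues of $\widehat{K}$ for $K \in \cK$.
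So for small $\e$ the operator $\widehat{R}$ has exactly one eigenvalue near $\rho$, and this eigenvalue is simple.
Its eigenspaces form a smooth real line bundle, which is trivial on a cover of degree at most two.
On this cover let $\varphi$ be a section with the same norm as a complex structure.

Suppose that $R$ is within $\e$ of $K \in \cK$ at some point.
Then $\varphi$ is within $O(\e)$ of one of the two complex structures $\pm J_K$ of $K$.
In particular $\varphi$ is invertible, and we can define
	\[ J = \varphi \, (-\varphi^2)^{-1/2} . \]
This is an orthogonal almost complex structure which commutes with $\varphi$, and (1) holds.
Rotating $K$ by an orthogonal map within $O(\e)$ of the identity, we may assume that $K$ is K\"{a}hler for $J$ and that $R = K + O(\e)$.
It remains to estimate $\xi$.

The equations $d_\nabla R = 0$ and $\operatorname{div} R = 0$ imply that $\Delta R$ is a universal quadratic expression in $R$.
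Commuting derivatives, $\Delta \nabla^k R$ is a sum of contractions of the tensors $\nabla^i R \otimes \nabla^{k-i} R$.
Since $|R|$ is bounded, the maximum principle applied to $|\nabla^k R|^2 + C_k |\nabla^{k-1} R|^2$, with $C_k$ large, bounds $|\nabla^k R|$ first for $k=1$ and then for $k=2$.
Locally $J$ is a smooth equivariant function of $R$, so $\nabla J$ and $\nabla^2 J$ are bounded too.
Thus the tensor $R^\fm = \frac12 (R + JRJ)$ satisfies $R^\fm = O(\e)$ and $\nabla^2 R^\fm = O(1)$.
Taylor's formula along geodesics of length $\sqrt{\e}$ gives $\nabla R^\fm = O(\sqrt{\e})$.
As $\xi$ is bounded, the same estimate holds if $D$ replaces $\nabla$ on any index.

Now write $\nabla = D + \operatorname{ad} \xi$ on the values of $R$, and take the $\fm$-components of the equations $\operatorname{div} R = 0$ and $d_\nabla R = 0$.
For unit vectors $X,Y,Z$ we obtain
	\begin{align}
	\sum_j [\xi_{e_j}, K(e_j,X)] &= O(\sqrt{\e}), \label{eqn:div} \\
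	[\xi_X, K(Y,Z)] + [\xi_Y, K(Z,X)] + [\xi_Z, K(X,Y)] &= O(\sqrt{\e}). \label{eqn:Bianchi}
	\end{align}
Put $Y = e_j$ and $Z = Je_j$ in \eqref{eqn:Bianchi}, and sum over $j$.
The first term gives $2\rho[\xi_X, J]$.
The other two give equal sums, as one sees by replacing the basis $(e_j)$ with $(Je_j)$.
Since $K(Je_j,X) = -K(e_j,JX)$, each of these sums is $O(\sqrt{\e})$ by \eqref{eqn:div}.
Finally $[\xi_X,J] = 2\xi_X J$, and so $\xi = O(\sqrt{\e})$.
\end{proof}

\subsection{Vanishing of the torsion $\xi$}\label{subsection:vanishing}

\begin{theorem}\label{thm:general}
Let $\cK$ be a compact $\mathrm{O}(2n)$-invariant set of admissible curvature tensors.
There exists $\e > 0$, depending only on $n$ and $\cK$, such that every closed Riemannian manifold with $\operatorname{div} R = 0$ which is $\e$-close to $\cK$ has a cover of degree at most two on which the metric is K\"{a}hler.
\end{theorem}

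\begin{proof}
Pass to the cover in Lemma \ref{lemma:J}, where $J$ is $\delta$-adapted with $\delta = O(\sqrt{\e})$.
By Hodge theory for the operator $d_D^* D$ on sections of $\fm$, we can write
	\[ \xi = \eta + Du, \qquad d_D^* \eta = 0, \]
with $u$ a smooth section of $\fm$.
We will bound each of $\eta$ and $u$ in terms of the other.

We start with $u$.
By Lemma \ref{lemma:J}(1), the endomorphism $\widehat{R}(\varphi)$ lies in $\fu$.
By \eqref{eqn:components} we have $R^\fm = d_D \eta + [F,u]$.
Hence
	\[ 0 = \frac12 \sum_j (d_D \eta)(e_j, \varphi e_j) + \Big[ \frac12 \sum_j F(e_j, \varphi e_j), \, u \Big] . \]
The bracket equals $\rho[J,u] + O(\delta)|u|$, and $|[J,u]| = 2|u|$.
So for small $\delta$ we have $|u| \leq C |d_D \eta|$ at each point, and therefore
	\begin{equation}\label{eqn:u}
	\|u\| \leq C' \|\eta\|_1 .
	\end{equation}

We turn to $\eta$.
The form $\zeta = [u,\eta]$ has values in $\fu$, and $d_D \zeta = [Du \wedge \eta] + [u, d_D \eta]$.
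Using $F = R^\fu + O(\delta)$ and the invariance of the inner product, we compute
	\begin{align*}
	Q(Du, \eta) &= \int_M \la [F,u], d_D \eta \ra + \la R^\fu, [Du \wedge \eta] \ra \\
	&= \int_M \la R^\fu, d_D \zeta \ra + O(\delta) \|u\| \|\eta\|_1 .
	\end{align*}
By \eqref{eqn:YM u} the last integral is $O(\delta)\|u\| \|\eta\|$.
On the other hand, \eqref{eqn:YM m} says that $Q(\eta,\eta) = -Q(Du,\eta)$.
Lemma \ref{lemma:stability} and \eqref{eqn:u} now give
	\[ c \, \|\eta\|_1^2 \leq Q(\eta,\eta) \leq C'' \delta \, \|\eta\|_1^2 . \]
Choose $\e$ so small that $C'' \delta < c$.
Then $\eta = 0$, and $u = 0$ by \eqref{eqn:u}.
Thus $\xi = 0$, which means that $\nabla J = 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eqn:CH admissible}, Theorem \ref{thm:general} applies to the set $\cK$ of all tensors $R_J$.
The resulting K\"{a}hler metric has negative Ricci curvature.
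So the canonical bundle is positive, and Kodaira's embedding theorem gives the last statement.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ST}]
We use the following theorem of Siu \cite{Siu}: a harmonic homotopy equivalence between compact K\"{a}hler manifolds of complex dimension at least two is biholomorphic or conjugate biholomorphic if the curvature of the target satisfies \eqref{eqn:A1}.

The canonical bundle of $X$ is ample (see \cite{GH}), so $X$ has a K\"{a}hler--Einstein metric $g_0$ of negative scalar curvature.
Suppose that $g$ is an Einstein metric on $X$ which is $\e$-close to $\C\H^n$, with $\e$ small.
Since $g$ is negatively curved, the identity is homotopic to a harmonic map $f : (X,g_0) \to (X,g)$.
Lift $f$ to the cover on which $g$ is K\"{a}hler.
Siu's theorem and the uniqueness of negative K\"{a}hler--Einstein metrics show that the lift is a homothety which preserves the complex structure up to sign.
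After scaling, $g_0$ therefore has curvature $R_J + O(\e)$, where $J$ is the complex structure of $X$.

By uniqueness, $g_0$ is invariant under the deck group.
So a component $N$ of the ramification locus is totally geodesic, and the curvatures of $TN$ and of its normal bundle $\nu$ are restrictions of the curvature of $g_0$.
If $\omega$ is the K\"{a}hler form, then Chern--Weil theory gives
	\[ \frac{\int_N c_1(\nu) \wedge \omega^{n-2}}{\int_N c_1(TN) \wedge \omega^{n-2}} = \frac1n + O(\e) . \]
But $\nu^{\otimes d}$ is the normal bundle of the branch divisor in the ball quotient, whose real first Chern class is $c_1(TN)/n$.
So the ratio equals $1/(nd) \leq 1/(2n)$.
This is a contradiction once $\e$ is small in terms of $n$.
\end{proof}

\subsection{Metrics with a short closed geodesic}
Identify $\C\H^n$ with the unit ball.
Let $\gamma_s$, for $s \in [0,1]$, be a smooth family of loxodromic elements of $\mathrm{PU}(n,1)$ with a common axis, and put $Z_s = \la \gamma_s \ra \backslash \C\H^n$.

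\begin{theorem}\label{thm:interpolation}
For every $\e > 0$ there is a metric $g$ on $Z_1$ such that
	\begin{enumerate}
	\item $g$ is the given complex hyperbolic metric outside a compact set,
	\item $(Z_1,g)$ contains an isometric copy of a neighborhood of the closed geodesic of $Z_0$,
	\item $g$ is $\e$-close to $\C\H^n$.
	\end{enumerate}
\end{theorem}

\begin{proof}
Remove the two endpoints of the axis from the closed ball and divide by $\gamma_s$.
This gives a smooth family of compact complex manifolds $\overline{Z}_s$ with strictly pseudoconvex boundary.
Trivialize the family, so that we have complex structures $J_s$ on one compact manifold $\overline{Z}$ and complex hyperbolic metrics $g_s$ on its interior.
The complex tangencies form a smooth family of contact structures on $Y = \partial \overline{Z}$.
By Gray's stability theorem this family is induced by an isotopy of $Y$.
Extending the isotopy to $\overline{Z}$, we may assume that the contact structure is independent of $s$.

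Fix a collar $Y \times [0,1)$ with second coordinate $\tau$, and put $t = \sqrt{\tau}$.
Locally on $Y$, choose a frame $X_1, \dots, X_{2n-2}$ of the contact distribution and a vector field $X_0$ transverse to it.
As in \cite{EMM}, we work in the frame
	\begin{equation}\label{eqn:frame}
	t \partial_t = 2\tau \partial_\tau, \qquad t^2 X_0, \qquad t X_1, \dots, t X_{2n-2} .
	\end{equation}
Its structure functions are smooth in $(y,t)$ up to $t=0$.

We claim that the coefficients of $g_s$ in this frame are smooth in $(y,t,s)$, and form a positive definite matrix, up to $t=0$.
In local ball coordinates $z$ for $J_s$, put $\psi = 1 - |z|^2$.
Then
	\[ g_s = \frac{d\psi^2 + (d\psi \circ J_s)^2}{4 \psi^2} + \frac{|dz|^2}{\psi} . \]
Here $\psi$ is $\tau$ times a smooth positive function.
For $j \geq 1$, both $d\psi(X_j)$ and $d\psi(J_s X_j)$ vanish on $Y$, and so are divisible by $\tau$.
This gives smoothness.
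At $t=0$ the first term of $g_s$ is positive definite on the span of the first two vectors in \eqref{eqn:frame} and vanishes on the others.
The second term does the opposite.
This proves the claim.

Let $r = -\log t$, and choose $r_1 > 0$ so that the closed geodesic of $g_0$ misses the set $\{ r \geq r_1 \}$.
For $L \geq 1$ choose a smooth function $\sigma$ with values in $[0,1]$ such that
	\begin{itemize}
	\item $\sigma(r) = 0$ for $r \leq r_1$ and $\sigma(r) = 1$ for $r \geq r_1 + L$,
	\item $|\sigma'|$ and $|\sigma''|$ are at most $C/L$, with $C$ independent of $L$.
	\end{itemize}
Define $g = g_{\sigma(r)}$ on the collar and $g = g_0$ elsewhere.
Then (1) and (2) hold.

Fix a point of the collar, and let $s$ be the value of $\sigma$ there.
At this point, the coefficients of $g$ and their first two derivatives along \eqref{eqn:frame} differ from those of $g_s$ by at most $C'/L$.
By the claim and the compactness of $Y$, the constant $C'$ is independent of the point and of $L$.
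The curvature tensor is a smooth function of these quantities and of the structure functions and their first derivatives, all of which range over a compact set.
So the curvature of $g$ is within $C''/L$ of that of the complex hyperbolic metric $g_s$.
Taking $L$ large proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flexible}]
Write $M = \Gamma \backslash \C\H^n$, and let $\gamma_1$ generate the stabilizer in $\Gamma$ of some axis.
Decreasing its translation length gives a family $\gamma_s$ in which $\gamma_0$ has translation length less than $\e$.
The metric $g$ of Theorem \ref{thm:interpolation} is standard outside a tube of some radius $r_0$ about the closed geodesic of $Z_1$.
It suffices to embed the tube of radius $r_0+1$ in a finite cover of $M$, since we can then replace the metric on it by $g$.

The elements $h \in \Gamma \setminus \la \gamma_1 \ra$ which take the axis to within $2r_0 + 2$ of itself form finitely many double cosets of $\la \gamma_1 \ra$.
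No such $h$ commutes with $\gamma_1$.
Since $\Gamma$ is residually finite, there is a finite quotient of $\Gamma$ in which $[h,\gamma_1]$ is nontrivial for a representative $h$ of each of these double cosets.
Let $\Gamma'$ be the preimage of the cyclic group generated by the image of $\gamma_1$.
Then $\Gamma'$ has finite index, contains $\gamma_1$, and misses all of the double cosets.
So the tube embeds in $\Gamma' \backslash \C\H^n$.
\end{proof}

\end{document}
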